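\documentclass[12pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,amsmath,mathrsfs,fullpage,hyperref}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\G}{\mathsf G}
\newcommand{\tG}{\widetilde{\mathsf G}}
\newcommand{\K}{\mathsf K}
\newcommand{\sH}{\mathsf H}
\newcommand{\sN}{\mathsf N}
\newcommand{\sZ}{\mathsf Z}
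\newcommand{\bN}{\mathbf N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\let\Re\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Campana points on group compactifications]{Campana points on bi-equivariant compactifications of linear algebraic groups}
\author{Claude}
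\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove log Manin's conjecture for klt Campana points, with a power saving error term, on bi-equivariant compactifications of arbitrary connected linear algebraic groups. For adjoint rigid line bundles the leading constant is the one predicted by Chow, Loughran, Takloo-Bighash and Tanimoto. We also count Darmon points, weak Campana points and more general $\mathcal M$-points, and on wonderful compactifications we treat orbifolds which are not klt.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Compactifications of algebraic groups account for many of the known cases of Manin's conjecture \cite{FMT,Pey95}. Harmonic analysis on the adelic group has settled it for tori \cite{BT98}, vector groups \cite{CT02}, two-sided compactifications of unipotent groups \cite{ST16} and wonderful compactifications of adjoint groups \cite{STT,GMO}. Very recently Takloo-Bighash, Tanimoto and Tschinkel \cite{TTT} treated the anticanonical height on one-sided compactifications of solvable groups and of semi-simple groups. They point out that Campana points need a separate analysis.

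The conjecture for klt Campana points is due to Pieropan, Smeets, Tanimoto and V\'arilly-Alvarado \cite{PSTV}, and it has been studied one class of groups at a time. There are results for vector groups \cite{PSTV}, the Heisenberg group \cite{Xiao} and tori \cite{PS,Str22,SS,MoeToric}. The work closest to ours is that of Chow, Loughran, Takloo-Bighash and Tanimoto \cite{CLTT}. They obtain the leading term for klt orbifolds on wonderful compactifications of adjoint groups whose quasi-split inner form has rank at least $2$, and they propose a formula for the leading constant in general. Here we treat all connected linear algebraic groups at once, and we save a power in the error term.

\subsection{The main result}

Let $\G$ be a connected linear algebraic group of positive dimension over a number field $F$. Let $X$ be a smooth projective \emph{bi-equivariant} compactification of $\G$, so that both left and right translations extend to $X$. We suppose that the boundary $D=\bigcup_{\alpha\in\cA}D_\alpha$ has strict normal crossings. Choose $m_\alpha\in\Z_{\ge1}\cup\{\infty\}$ and put
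\[
\epsilon_\alpha=1-1/m_\alpha,\qquad D_\epsilon=\sum_{\alpha\in\cA}\epsilon_\alpha D_\alpha .
\]
Fix a finite set of places $S_0$ containing the archimedean ones, and a regular projective model of $X$ over $\cO_{F,S_0}$. These data determine the set $\G(F)_\epsilon$ of Campana points in $\G(F)$ (Section~\ref{sec:types}). Let $\cL$ be a big line bundle $L$ with a smooth adelic metric. For $\mathcal S\subset\G(F)$ write
\[
\sN(\mathcal S,\cL,B)=\#\{\gamma\in\mathcal S:\sH_\cL(\gamma)\le B\}.
\]
Let $a$ be the least real number for which $aL+K_X+D_\epsilon$ lies in the pseudo-effective cone $\Eff^1(X)$, and let $b$ be the codimension of the smallest face containing this class. One calls $L$ \emph{adjoint rigid} if this class has Iitaka dimension $0$.

\begin{theo}\label{theo:main}
Suppose that $\epsilon_\alpha<1$ for all $\alpha$ and that $\G(F)_\epsilon\neq\emptyset$. There are $\eta>0$ and a polynomial $P$ of degree $b-1$, with positive leading coefficient, such that
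\begin{equation}\label{eq:main}
\sN(\G(F)_\epsilon,\cL,B)=B^aP(\log B)+O(B^{a-\eta}),\qquad B\to\infty .
\end{equation}
If $L$ is adjoint rigid, then the leading coefficient of $P$ is the constant of \cite[Conjecture~8.3]{CLTT}.
\end{theo}

For wonderful compactifications this removes the rank hypothesis from \cite[Theorem~1]{CLTT} and replaces its factor $1+o(1)$ by a power saving. The theorem applies equally to groups such as $\GL_n$, its parabolic subgroups and their unipotent radicals.

The proof works for other conditions on the intersection multiplicities with $D$. These lead to the $\mathcal M$-points of Moerman \cite{Moe}, which include Darmon points and weak Campana points.

\begin{theo}\label{theo:M}
Let $\delta$ be a proper system of multiplicity conditions along $D$ (Definition~\ref{def:delta}), and suppose that the set $\G(F)_\delta$ of points satisfying it is non-empty. Then \eqref{eq:main} holds for $\G(F)_\delta$, with the invariants $a,b$ of Section~\ref{sec:ab} and with $P$ of degree $b-1$ and positive leading coefficient. Here it suffices that $D$ has strict normal crossings over $\overline F$.
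\end{theo}

On wonderful compactifications we can also remove the klt hypothesis. Write $L=\sum\lambda_\alpha D_\alpha$ and $-K_X=\sum\rho_\alpha D_\alpha$. Let $\cA'$ be the set of $\alpha$ such that $\epsilon_\alpha<1$ or $D_\alpha(F_v)\ne\emptyset$ for some $v\in S_0$. If $\cA'$ is empty, the height is bounded on $\G(F)_\epsilon$. Otherwise we redefine
\[
a=\max_{\alpha\in\cA'}\frac{\rho_\alpha-\epsilon_\alpha}{\lambda_\alpha},\qquad b=b_0+\sum_{v\in S_0}d_v .
\]
Here $b_0$ counts the $\alpha$ which attain the maximum and have $\epsilon_\alpha<1$. The $D_\alpha$ which attain the maximum and have $\epsilon_\alpha=1$ form a divisor, and $d_v$ is the largest number of its geometric components through a point of $X(F_v)$.

\begin{theo}\label{theo:dlt}
Let $X$ be the wonderful compactification of a semi-simple adjoint group $\G$, with arbitrary weights $\epsilon_\alpha$. Suppose that $\cA'$ and $\G(F)_\epsilon$ are non-empty. Then $\sN(\G(F)_\epsilon,\cL,B)\asymp B^a(\log B)^{b-1}$. Moreover
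\[
\sN(\G(F)_\epsilon,\cL,B)\sim cB^a(\log B)^{b-1}
\]
for some $c>0$, except possibly when $b_0=0$ and the places with $d_v>0$ are all finite and lie over one prime.
\end{theo}

The exception is needed. Let $\G$ be the projective group of the Hamilton quaternions over $\Q$, with $\epsilon=1$ and $S_0=\{\infty,3\}$. The height given by the reduced norm takes only powers of $3$ as values on $\G(F)_\epsilon$, so there is no such asymptotic formula. The case $\epsilon_\alpha\in\{0,1\}$ was studied in \cite{TT13,Chow}.

We do not treat weights $\epsilon_\alpha=1$ for general $\G$, nor one-sided compactifications.

\subsection{The leading constant}

For every big $L$ we express the leading constant as a limit of integrals of a non-negative function on the adelic group; see \eqref{eq:lead}. When $L$ is adjoint rigid this function is a finite sum of automorphic characters, and these come from the Campana Brauer group. The comparison follows the pattern of \cite{Lou18,LTT,CLTT}. Our normalizations are stated in Section~\ref{sec:constant}.

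\subsection{Methodology}

We write the height zeta function as a finite sum of matrix coefficients of an Euler product of operators on $\mathsf L^2(\G(F)\backslash\G(\A_F))$. As in \cite{GMO}, we never decompose this space into irreducible representations.

Each way of meeting the boundary at a prime gives an averaging operator. Theorem~\ref{thm:key} attaches to it a normal subgroup with two properties. On vectors fixed by the subgroup, the operator is essentially a central translation, and its Euler product is an operator-valued Hecke $L$-function. On the orthogonal complement, products of the operators over many primes have small matrix coefficients. For semi-simple subgroups the decay comes from property $(\tau)$. For unipotent subgroups we take iterated commutators until the pole along the boundary becomes central in the unipotent radical, and then estimate an exponential sum. This is a version of the van der Corput argument on nilmanifolds (see \cite{GT}); a related squaring argument appears in \cite{TTT}. The characters of $\G$ are handled by an elementary lemma on cones, which plays the role of the iterated residues of \cite{BT98}.

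\subsection{Structure of the paper}

Section~\ref{sec:notation} fixes notation and recalls the spectral gap. Section~\ref{sec:Campana} contains the geometry and defines the invariants, and Section~\ref{sec:heights} passes from heights to operators. The height integrals are studied in Sections~\ref{sec:I} and~\ref{sec:II}. We prove Theorem~\ref{theo:M} and the formula \eqref{eq:main} in Section~\ref{sec:pole}, identify the constant in Section~\ref{sec:constant}, and prove Theorem~\ref{theo:dlt} in Section~\ref{sec:dlt}.

\section{Notation, conventions, and preliminaries}\label{sec:notation}

\subsection{Number fields}

We write $\A=\A_F$, $F_\infty=F\otimes\R$, and $\Gamma$ for the absolute Galois group of $F$. At a finite place $v$ we have the ring of integers $\cO_v$, a uniformizer $\varpi_v$ and the residue field $k_v$ of order $q_v$. We fix a non-trivial character $\psi=\prod\psi_v$ of $\A/F$ and use self-dual measures. The norm of an ideal $\fa$ is $|\fa|$.

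The letter $S$ denotes a finite set of places, containing the archimedean ones, which we enlarge finitely many times. In particular, each of the finitely many varieties and maps that we construct has good reduction outside $S$. We put $F_S=\prod_{v\in S}F_v$. Implied constants may depend on the fixed data, including test functions, but not on places outside $S$ or on ideals. The symbol $\E$ denotes an average.

\subsection{Algebraic groups}\label{sec:groups}

Let $N$ be the unipotent radical of $\G$ and $M$ the lattice of $F$-characters of $\G$. For $y=\sum y_i\chi_i\in M_\R$ and $g\in\G(\A)$, put $|g|^y=\prod|\chi_i(g)|_\A^{y_i}$.

Pulling back a $z$-extension of $\G/N$, we get a central extension $\tG\to\G$ by a quasi-trivial torus, such that the derived group $\G^{\rm sc}$ of a fixed Levi subgroup of $\tG$ is simply connected. The map $\tG\to\G$ has a rational section and is surjective on rational and on adelic points. We identify the unipotent radical of $\tG$ with $N$.

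A \emph{simply connected normal subgroup} will mean a normal $F$-subgroup $\bN=N'H$ of $\tG$, where $N'\subset N$ and $H$ is a product of $F$-simple factors of $\G^{\rm sc}$. Such a group has trivial $\mathrm H^1$ at finite places and satisfies the Hasse principle \cite[Theorems~6.4 and~6.6]{PR}. Together with Lang's theorem this gives the following lifting property.
\begin{enumerate}
\item[(L)] An element of $(\tG/\bN)(\A)$ whose archimedean part lies in the identity component lifts to $\tG(\A)$. If it is also $F$-rational, it lifts to $\tG(F)$.
\end{enumerate}

\subsection{Measures and the regular representation}

Let $\omega$ be a left invariant form of top degree on $\G$, and let $\overline M$ be the Galois module of geometric characters. We use the left Haar measure
\begin{equation}\label{eq:tam}
\mathrm dg=\mathsf L^*(\overline M,1)^{-1}\prod_v\mathsf L_v(\overline M,1)\,|\omega|_v ,
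\end{equation}
where $\mathsf L^*$ is the leading coefficient of the Artin $L$-function and $\mathsf L_v=1$ at infinity. We factor it as $\prod\mathrm dg_v$ so that $\G(\cO_v)$ has volume $1$ for $v\notin S$.

Twisting by the modular character gives a right Haar measure $\mathrm dx$. By the product formula it descends to an invariant measure on $Y=\G(F)\backslash\G(\A)$. Let $\pi$ be the unitary representation of $\G(\A)$, and of $\tG(\A)$, on $\cH=\mathsf L^2(Y)$ by right translation. Put $\pi(f)=\int f(g)\pi(g)\,\mathrm dg$. An operator is \emph{central} if it lies in the centre of the von Neumann algebra generated by $\pi(\G(\A))$.

A \emph{slab} is the preimage of a compact set under the map $Y\to M_\R^\vee$, $x\mapsto(y\mapsto\log|x|^y)$. Slabs have finite volume \cite{Borel}. For a simply connected normal subgroup $\bN$, put
\begin{equation}\label{eq:PN}
P_\bN\phi(x)=\int_{\bN(F)\backslash\bN(\A)}\phi(nx)\,\mathrm dn ,
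\end{equation}
with the invariant probability measure. We have $\int_YP_\bN\phi=\int_Y\phi$, since both sides define invariant measures and they agree on slabs. Hence $P_\bN$ is the orthogonal projection onto the $\bN(\A)$-invariant vectors, and it is central. If $\bN$ is unipotent, then $P_\bN\cH$ is the corresponding space for $\G/\bN$, and $P_\bN$ preserves compactness of supports.

\subsection{The spectral gap}

We use property $(\tau)$ in the following form. It rests on \cite{Clozel,Oh}; see \cite[Section~3]{GMO} and \cite[Section~4]{EMMV}.

\begin{thm}\label{thm:tau}
Let $H$ be a simply connected $F$-simple group. There is $\theta>0$ with the following property for almost all $v$. If $K'\subset H(F_v)$ is hyperspecial, $\phi\in\mathsf L^2(H(F)\backslash H(\A))$ is $K'$-invariant of mean zero, and $h\in H(F_v)\setminus K'$, then $|\langle h\phi,\phi\rangle|\le q_v^{-\theta}\|\phi\|^2$.
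\end{thm}

\begin{coro}\label{cor:tau}
Let $N'\subset N$ and $N'H$ be normal in $\tG$, where $H$ is an $F$-simple factor of $\G^{\rm sc}$. For almost all $v$, every $H(\cO_v)$-invariant $\phi\in(P_{N'}-P_{N'H})\cH$ satisfies
\[
|\langle\pi(h)\phi,\phi\rangle|\le q_v^{-\theta}\|\phi\|^2,\qquad h\in H(F_v)\setminus H(\cO_v).
\]
\end{coro}

\begin{proof}
The group $\G$ acts on $H\cong N'H/N'$ by conjugation. For almost all $x$, the function $\phi_x(h')=\phi(h'x)$ on $H(F)\backslash H(\A)$ has mean zero and is fixed by $x_vH(\cO_v)x_v^{-1}$. We have $\|\phi\|^2=\int_Y\|\phi_x\|^2\,\mathrm dx$ and $\langle\pi(h)\phi,\phi\rangle=\int_Y\langle xhx^{-1}\phi_x,\phi_x\rangle\,\mathrm dx$. Now apply Theorem~\ref{thm:tau}.
\end{proof}

\section{Campana points on bi-equivariant compactifications}\label{sec:Campana}

\subsection{The effective cone}

There is an exact sequence
\[
0\to M\xrightarrow{\dv}\Z^\cA\to\Pic X\to\Pic\G\to0,
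\]
and $\Pic\G$ is finite. Write $-\dv\omega=\sum\rho_\alpha D_\alpha$. The left invariant vector fields extend to $X$ and are tangent to $D$, so $\rho_\alpha\ge1$.

\begin{lem}\label{lem:eff}
The cone $\Eff^1(X)$ is generated by the $D_\alpha$.
\end{lem}

\begin{proof}
A multiple of any effective class is represented by a divisor $D'$ supported on $D$. The space $\mathrm H^0(X,D')\subset F[\G]$ is non-zero and stable under translations on both sides. Choose a basis $f_1,\dots,f_k$ and points $h_j\in\G(F)$ with $\det(f_i(h_j))\ne0$. By left stability, $g\mapsto\det(f_i(gh_j))$ is a non-zero multiple of a character $\chi$. By right stability each entry lies in $\mathrm H^0(X,D')$. So $\dv\chi+kD'\ge0$.
\end{proof}

\subsection{Campana points and types}\label{sec:types}

A point $\gamma\in\G(F)$ is a \emph{Campana point} if, for all $v\notin S_0$ and all $\alpha$, its intersection multiplicity at $v$ with the closure of $D_\alpha$ in the model is $0$ or at least $m_\alpha$.

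The following formalism is that of \cite{Moe}. Let $(D_i)_{i\in\overline\cA}$ be the geometric components of $D$. A \emph{type} is a pair $\tau=(w,\Sigma)$, where $0\ne w\in\Z_{\ge0}^{\overline\cA}$ and $\Sigma$ is an irreducible component of $\bigcap_{w_i>0}D_i$. For $\sigma\in\R^\cA$ put $\langle\sigma,\tau\rangle=\sum_i\sigma_{\alpha(i)}w_i$, where $D_i\subset D_{\alpha(i)}$.

For each $v\notin S$ fix a place of $\overline F$ above $v$. A point $g\in\G(F_v)\setminus\G(\cO_v)$ then has a type: $w_i$ is its intersection multiplicity with $D_i$, and $\Sigma$ is the component to which it reduces. This type is fixed by the decomposition group and depends only on $\G(\cO_v)g\G(\cO_v)$.

\begin{defn}\label{def:delta}
Let $\fM$ be a $\Gamma$-stable set of types which, for each $i\in\overline\cA$, contains a type with $w$ supported at $i$. A \emph{proper system of multiplicity conditions} is a product $\delta=\prod\delta_v$ of indicator functions on the groups $\G(F_v)$ such that:
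\begin{enumerate}
\item $\delta_v=1$ for archimedean $v$;
\item for finite $v$, the function $\delta_v$ is bi-invariant under a compact open subgroup;
\item for almost all $v$, the support of $\delta_v$ consists of $\G(\cO_v)$ and the points with type in $\fM$.
\end{enumerate}
We put $\G(F)_\delta=\{\gamma\in\G(F):\delta(\gamma)=1\}$.
\end{defn}

In Theorem~\ref{theo:main} each $D_\alpha$ is smooth, so conjugate geometric components are disjoint. The klt Campana points therefore correspond to the set $\fM$ of types with $w_i=0$ or $w_i\ge m_{\alpha(i)}$ for all $i$. Condition (2) is checked in Section~\ref{sec:localheights}.

\subsection{The invariants}\label{sec:ab}

Put
\[
\cP=\{\sigma\in\R^\cA:\langle\sigma,\tau\rangle\ge1\text{ for all }\tau\in\fM\}.
\]
The hypothesis on $\fM$ forces all coordinates of $\sigma\in\cP$ to be positive. So only the finitely many minimal $w$ matter, and $\cP$ is a rational polyhedron, stable under addition of $\R_{\ge0}^\cA$.

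Let $a$ be the least real number such that $aL+K_X+D$ is the class of $\sum\sigma_\alpha D_\alpha$ for some $\sigma\in\cP$. It exists and is positive, because $L$ is big and $\sum(\sigma_\alpha+\rho_\alpha-1)D_\alpha$ is effective and non-zero. Among these $\sigma$, fix one for which the finite set of \emph{critical types}
\[
\cC=\{\tau\in\fM:\langle\sigma,\tau\rangle=1\}
\]
is smallest. Averaging two choices shows that $\cC$ does not depend on the choice. We represent $L$ by $\sum\lambda_\alpha D_\alpha$, where
\[
\lambda_\alpha=(\sigma_\alpha+\rho_\alpha-1)/a>0 .
\]
Let $\cT$ be a set of representatives of $\cC/\Gamma$. For $\tau\in\cT$ put $\ell_\tau=\langle\lambda,\tau\rangle>0$, and define $p_\tau\in M_\R^\vee$ by $p_\tau(y)=\langle\dv y,\tau\rangle$. For $t\in\R^\cT$ set
\[
\ell(t)=\sum t_\tau\ell_\tau,\qquad p(t)=\sum t_\tau p_\tau,\qquad\text{and put}\quad b=\dim\ker p .
\]

\begin{lem}\label{lem:positive}
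The set $\cT$ is non-empty, and $\ker p$ contains a vector with all coordinates positive.
\end{lem}

\begin{proof}
If $\cC$ were empty, $\sigma$ would be interior to $\cP$ and $a$ would not be minimal. Suppose that $p_\tau(y)\ge0$ for all $\tau\in\cT$. Then $\sigma+\varepsilon\dv y\in\cP$ for small $\varepsilon>0$, so the minimality of $\cC$ gives $p_\tau(y)=0$ for all $\tau\in\cT$. Stiemke's lemma now yields the vector.
\end{proof}

For Campana points, $\cP$ is given by $\sigma_\alpha\ge1/m_\alpha$. Then
\begin{equation}\label{eq:E}
E=\sum(\sigma_\alpha-1/m_\alpha)D_\alpha
\end{equation}
has the largest support among the effective boundary divisors in the class $aL+K_X+D_\epsilon$. We may identify $\cT$ with the set of $\alpha$ not occurring in $E$. By Lemma~\ref{lem:eff}, the smallest face of $\Eff^1(X)$ containing $E$ is spanned by the components of $E$. Its codimension is the dimension of the cokernel of $M_\R\to\R^\cT$, which is $b$. So $a$ and $b$ are the invariants of Theorem~\ref{theo:main}. The same holds for Darmon points, where $m_{\alpha(i)}\mid w_i$.

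\begin{exam}
Suppose that $2\le m_\alpha<\infty$ for all $\alpha$. Weak Campana points are given by $\sum w_i/m_{\alpha(i)}\ge1$. The polyhedron $\cP$ and the rank of $p$ are the same as for Campana points. So $a$ is unchanged, and $b$ grows by the number of orbits of critical types involving at least two components, in agreement with \cite[Theorem~1.7]{Moe}. On the wonderful compactification of a split adjoint group of rank $r$, with all $m_\alpha=m$ and $L$ a multiple of $-K_X-D_\epsilon$, we get $b=\binom{m+r-1}{r-1}$.
\end{exam}

\section{Height functions}\label{sec:heights}

\subsection{Local heights}\label{sec:localheights}

Fix smooth adelic metrics on the bundles $\cO(D_\alpha)$, with canonical sections $\mathsf f_\alpha$. The function $|\cdot|^y$ is trivial on $\G(F)$. So, whichever representative $\lambda$ of $L$ is used, $\sH_\cL$ extends to a function $\sH=\prod\sH_v$ on $\G(\A)$ such that $\sH_v\prod_\alpha\|\mathsf f_\alpha\|_v^{\lambda_\alpha}$ is a smooth positive function on $X(F_v)$, equal to $1$ for $v\notin S$. At finite places, smooth means locally constant.

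Since each $D_\alpha$ is invariant, $\sH_v(xgx')/\sH_v(g)$ extends to a smooth positive function of $(x,x',g)\in\G(F_v)^2\times X(F_v)$. As $X(F_v)$ is compact, this has three consequences.
\begin{enumerate}
\item[(H1)] For finite $v$, the function $\sH_v$ is bi-invariant under a compact open subgroup.
\item[(H2)] A derivative of $\sH^{-s}$ by left and right invariant differential operators on $\G(F_\infty)$ equals $\sH^{-s}$ times a polynomial in $s$ with coefficients in $C^\infty(X(F_\infty))$.
\item[(H3)] The ratio $\sH(xgx')/\sH(g)$ tends to $1$, uniformly in $g$, as $x,x'\to1$ in $\G(F_\infty)$.
\end{enumerate}
Applying (H1) to the metrics of the model verifies condition (2) of Definition~\ref{def:delta} for Campana points.

Fix a compact open subgroup $\K=\prod_{v<\infty}\K_v$ under which $\sH$ and $\delta$ are bi-invariant, with $\K_v=\G(\cO_v)$ for $v\notin S$. We also fix $\gamma_0\in\G(F)_\delta$ and assume that $\gamma_0\in\K_v$ for $v\notin S$.

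\subsection{The height zeta function}

Put
\[
\sZ(s)=\sum_{\gamma\in\G(F)}\delta(\gamma)\sH(\gamma)^{-s}.
\]
Let $C^l_c(Y)^\K$ denote the compactly supported $\K$-invariant functions which are $l$ times continuously differentiable at infinity. For $\kappa\in C^\infty(X(F_\infty))$, $s\in\C$ and $y\in M_\R$, let
\[
f=f_{s,y}:\ g\mapsto\kappa(g_\infty)\,\delta(g)\,\sH(g)^{-s}|g|^y .
\]
We write $f=f_S\prod_{v\notin S}f_v$. By Lemma~\ref{lem:local} below, $f_{s,0}$ is integrable for $\Re s>a$.

Let $h_1,h_2$ be real continuous functions of compact support on $\G(\A)$, and put $\phi_i(x)=\sum_{\gamma\in\G(F)}h_i(\gamma x)$. Substituting $x^{-1}\gamma g$ for $g$ and unfolding gives
\begin{equation}\label{eq:unfold}
\langle\pi(f)\phi_1,\phi_2\rangle=\sum_{\gamma\in\G(F)}\iint f(x^{-1}\gamma g)\,h_1(g)h_2(x)\,\mathrm dg\,\mathrm dx .
\end{equation}
With $\kappa=1$ and $h_i\ge0$, this and (H3) show that $\sZ(s)$ converges for $\Re s>a$.

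\begin{prop}\label{prop:param}
For every $l$, the function $\sZ(s)$ is a finite sum of terms $s^j\langle\pi(f_{s,0})\phi_1,\phi_2\rangle$, where $j\ge0$, $\kappa\in C^\infty(X(F_\infty))$ and $\phi_1,\phi_2\in C_c^l(Y)^\K$ are independent of $s$.
\end{prop}

\begin{proof}
We use a device of Duflo and Labesse (see \cite[Section~4]{Arthur}). Let $\Delta$ be a high power of a left invariant elliptic operator on $\G(F_\infty)$. Cutting off a local fundamental solution gives $h,h'\in C_c^l(\G(F_\infty))$ with $\varphi(1)=\int(h\varphi+h'\Delta\varphi)$ for all smooth $\varphi$. Apply this in both variables to $(x,g)\mapsto\sH(x^{-1}\gamma g)^{-s}$, and average both variables over $\K$. The claim follows from (H2) and \eqref{eq:unfold}.
\end{proof}

\section{Height integrals I: local computations}\label{sec:I}

\subsection{The Euler factors}

For $\tau\in\cT$ let $F_\tau$ be the fixed field of its stabilizer in $\Gamma$. Call a prime $\fp$ of $F_\tau$ \emph{good} if it lies over some $v\notin S$ and $(F_\tau)_\fp=F_v$. The good primes over $v$ correspond to the conjugates of $\tau$ fixed by the decomposition group. Let $\Omega_\fp\subset\G(F_v)$ be the set of points of the corresponding type. It is compact, open and bi-$\K_v$-invariant. Put
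\[
T_\fp=\E_{g\in\Omega_\fp}\,\pi(g).
\]
A \emph{good ideal} $\fa$ is a product of good primes lying over distinct places of $F$. We put $T_\fa=\prod_{\fp\mid\fa}T_\fp$, so that $\|T_\fa\|\le1$.

For any type put $s_\tau=\langle\sigma+(s-a)\lambda+\dv y,\tau\rangle$. Thus
\[
s_\tau=1+(s-a)\ell_\tau+p_\tau(y),\qquad\tau\in\cT .
\]

\begin{lem}\label{lem:local}
There are $\eta,\eta_0>0$ such that the following hold for $\Re s>a-\eta$ and $|y|<\eta$.
\begin{enumerate}
\item The operator $\pi(f_S)$ is holomorphic in $s$ and bounded in vertical strips.
\item For $v\notin S$, the operator $\pi(f_v)$ is holomorphic in $s$, and on $\cH^\K$ we have, in operator norm,
\[
\pi(f_v)=1+\sum_{\tau\in\cT}\ \sum_{\fp\mid v\text{ good}}q_v^{-s_\tau}T_\fp+O(q_v^{-1-\eta_0}).
\]
\end{enumerate}
Moreover $f_{s,0}$ is integrable for $\Re s>a$.
\end{lem}

\begin{proof}
As all $\sigma_\alpha$ are positive, each coordinate of $\sigma+(\Re s-a)\lambda+\dv y$ is at least $(1-O(\eta))\sigma_\alpha$. So $|f_S|\,\mathrm dg$ is bounded by a smooth measure on $X(F_S)$ times powers of the $\|\mathsf f_\alpha\|_v$ with exponents greater than $-1$. This is integrable \cite[Lemma~4.1]{CT10}, which gives (1).

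Let $v\notin S$ and let $\tau=(w,\Sigma)$ be fixed by Frobenius. By the Lang--Weil estimate, $\Sigma$ has $q_v^{\dim\Sigma}(1+O(q_v^{-1/2}))$ points over $k_v$ lying on no further component of $D$. On the residue disc of such a point, each Frobenius orbit of components through it is cut out by one coordinate with values in an unramified extension of $F_v$. Prescribing the valuations of these coordinates, we find that the points of type $\tau$ have volume
\[
q_v^{\langle\rho-\mathbf 1,\tau\rangle}(1+O(q_v^{-1/2})),
\]
uniformly in $\tau$. For $\tau\in\fM$, the function $f_v$ is constant on this set, with integral $q_v^{-s_\tau}(1+O(q_v^{-1/2}))$. On $\fM\setminus\cC$ the numbers $\langle\sigma,\tau\rangle$ exceed $1$ by a fixed amount and grow linearly in $w$. So these types contribute $O(q_v^{-1-\eta_0})$ in total. This gives (2) and the integrability.
\end{proof}

\subsection{The divisor attached to a type}\label{sec:divisor}

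Fix $\tau=(w,\Sigma)\in\cT$. If $w$ has at least two non-zero entries, blow up $\Sigma$, which is smooth, invariant and defined over $F_\tau$. Let $w_0$ be the least non-zero entry. The points of type $\tau$ are exactly the points of one type on the blow-up: the multiplicity is $w_0$ along the exceptional divisor, and each non-zero $w_i$ becomes $w_i-w_0$. The sum of the multiplicities drops, so after finitely many steps only one component is involved.

Deleting the other components, we obtain a smooth $\G\times\G$-variety $X_\tau=\G\sqcup D_\tau$ over $F_\tau$, where $D_\tau$ is a smooth geometrically irreducible divisor. For some $m\ge1$, the set $\Omega_\fp$ consists of the $\cO_v$-points of $X_\tau$ meeting $D_\tau$ with multiplicity $m$. We have $m\ord_{D_\tau}\chi=p_\tau(\chi)$ for $\chi\in M$. Let $\mathsf t$ be an equation of $D_\tau$ at its generic point.

Let $W$ be an affine space or a connected linear group. A rational map from $X_\tau\times W$ to an affine variety \emph{has a pole} if it is not defined at the generic point of $D_\tau\times W$. The reductions of the points of $\Omega_\fp\times W(\cO_v)$ are uniformly distributed on $(D_\tau\times W)(k_v)$. Hence:
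\begin{enumerate}
\item[(P1)] Outside a proportion $O(q_v^{-1})$ of $\Omega_\fp\times W(\cO_v)$, a map with a pole takes non-integral values, and a map without a pole takes integral values.
\item[(P2)] A morphism on $\G\times W$ without a pole extends to $X_\tau\times W$, by normality. So it is integral on all of $\Omega_\fp\times W(\cO_v)$.
\end{enumerate}

\subsection{Exponential sums}

Let $N'\subset N$ be a normal $F$-subgroup of $\G$, and view the centre $Z$ of $N/N'$ as a vector space. Let $W$ be an affine space and $z:X_\tau\times W\dashrightarrow Z$ a rational map over $F_\tau$. Let $V(z)\subset Z_{F_\tau}$ be the smallest subspace modulo which $z$ has no pole. Let $N(z)\subset N$ be the preimage of the smallest $F$-subspace of $Z$ containing $V(z)$. On $P_{N'}\cH$ put
\[
A_\fp=\E_{(g,k)\in\Omega_\fp\times W(\cO_v)}\,\pi(z(g,k)),\qquad A_\fa=\prod_{\fp\mid\fa}A_\fp .
\]

\begin{lem}\label{lem:fourier}
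Suppose that $V(z)$ is stable under conjugation by $\G$, so that $N(z)$ is normal. If $l$ is large, then for $\phi\in C_c^l(Y)^\K$ and good ideals $\fa$ we have
\[
\|A_\fa(P_{N'}-P_{N(z)})\phi\|\ll|\fa|^{-1/3}.
\]
\end{lem}

\begin{proof}
We begin with one prime. Let $\xi\in Z^*(\cO_v)$ be non-zero modulo $\fp$ on $V(z)$. We claim that
\begin{equation}\label{eq:expsum}
\E_{\Omega_\fp\times W(\cO_v)}\,\psi_v(\xi(z))\ll q_v^{-1/2}.
\end{equation}
At a cost of $O(q_v^{-1})$ we may work on an affine open set meeting $D_\tau\times W$, on which $\mathsf t^dz$ is regular for some $d$ and $\mathsf t$ is one of a system of \'etale coordinates. Taylor expansion in $\mathsf t$ gives the polar part of $z$ in the form
\[
\sum_{i=1}^d\mathsf t^{-i}\sum_jb_je_{ij},\qquad e_{ij}\in Z(F_\tau),
\]
where the $b_j$ are linearly independent functions on $D_\tau\times W$. The $e_{ij}$ span $V(z)$. Both statements persist modulo $\fp$. So one of the functions $c_i=\sum_jb_j\xi(e_{ij})$ is a unit on all but a proportion $O(q_v^{-1})$ of the residue discs.

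On such a disc, fix the coordinates other than $\mathsf t$ and write $\mathsf t=\varpi_v^m/x$, with $x$ uniform in $\cO_v^\times$. Modulo $\cO_v$ we have $\xi(z)=\varpi_v^{-n}R(x)$, where $n\ge1$ and $R\in\cO_v[x]$ has degree at most $d$ and non-constant reduction. We may assume that the residue characteristic exceeds $d$. If $n=1$, Weil's bound applies. If $n\ge2$, the integral vanishes on each residue class where $R'$ is a unit, and at most $d-1$ classes remain. This proves \eqref{eq:expsum}.

Replace $\phi$ by $P_{N'}\phi$, and let $\phi_\xi(x)$, for $\xi\in Z^*(F)$, be the Fourier coefficients of $n\mapsto\phi(nx)$ on $Z(F)\backslash Z(\A)$. The function to be bounded is
\[
x\mapsto\sum_{\xi|_{V(z)}\ne0}\phi_\xi(x)\prod_{\fp\mid\fa}\E\,\psi_v\bigl(\xi(x_vzx_v^{-1})\bigr).
\]
Since $Z(F)\backslash Z(\A)$ is compact, its support lies in a compact set independent of $\fa$. It therefore suffices to bound it pointwise for $x$ in a fixed compact subset of $\G(\A)$. There $\phi_\xi(x)$ vanishes unless $\xi$ lies in a fixed lattice, and $\phi_\xi(x)\ll(1+\|\xi\|)^{-l}$.

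Apart from a fixed finite set of places, $\xi$ is integral and $x_v\in\K_v$, so $x_v$ preserves the integral points of $V(z)$. Choose $i,j$ with $\xi(e_{ij})\ne0$. Then \eqref{eq:expsum} bounds the factor at $\fp$ by $q_v^{-1/3}$, unless $\fp$ divides $\xi(e_{ij})$. The product of the norms of these exceptional primes is $O(\|\xi\|^{[F_\tau:\Q]})$. For large $l$ the sum over $\xi$ is thus $O(|\fa|^{-1/3})$.
\end{proof}

\section{Height integrals II: the normal subgroup attached to a type}\label{sec:II}

\begin{thm}\label{thm:key}
For each $\tau\in\cT$ there are a simply connected normal subgroup $\bN_\tau$, with projection $P_\tau=P_{\bN_\tau}$, a homomorphism $\nu_\tau$ from $\Res_{F_\tau/F}\Gm$ to the centre of $\tG/\bN_\tau$, and constants $l,\theta>0$ with the following properties.
\begin{enumerate}
\item For an idele $x$ of $F_\tau$ which is positive at the real places, choose a lift $g\in\tG(\A)$ of $\nu_\tau(x)$ and put $U_\tau(x)=\pi(g)P_\tau$. This defines a unitary representation of the idele class group of $F_\tau$ on $P_\tau\cH$ by central operators. We have $|g|^y=|x|^{p_\tau(y)}$.
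\item For each good $\fp$ there is $\Omega'_\fp\subset\Omega_\fp$, of relative measure $1-O(q_v^{-1})$, such that $\pi(g)P_\tau=U_\tau(\varpi_\fp)$ on $\cH^\K$ for all $g\in\Omega'_\fp$.
\item Let $\phi_1,\phi_2\in C_c^l(Y)^\K$. For every good ideal $\fa$, and every bounded operator $A$ on $\cH^\K$ commuting with $T_\fa$ and with the central operators,
\[
|\langle AT_\fa(1-P_\tau)\phi_1,\phi_2\rangle|\ll\|A\|\,|\fa|^{-\theta}.
\]
\end{enumerate}
\end{thm}

\begin{proof}
Call a central projection $\Pi$ \emph{negligible} if, for some $l,\theta>0$, either $\|T_\fa\Pi\phi\|\ll|\fa|^{-\theta}$ for all $\phi\in C_c^l(Y)^\K$, or the same holds with $T_\fa^*$ in place of $T_\fa$. To prove (3) it suffices to write $1-P_\tau$ as a finite sum of negligible projections, since $T_\fa\Pi$ can be moved to either side of the inner product. We build $\bN_\tau$ in stages, starting from $N'=1$.

\medskip\noindent\emph{Step 1: poles in the action on the unipotent radical.}
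Let $\overline N=N/N'$, with Lie algebra $\mathfrak n$ and centre $Z$. Suppose that $g\mapsto\Ad(g^{-1})\in\operatorname{End}(\mathfrak n)$ has a pole. Put $u_0=g$, and define morphisms $u_i:\G\times\overline N^i\to\overline N$ by
\[
u_i=k_i^{-1}u_{i-1}^{-1}k_iu_{i-1},\qquad i\ge1 .
\]
If $u_{i+1}$ has no pole, then neither has $\Ad(u_i^{-1})|_{\mathfrak n}$: use (P2) and differentiate at $k_{i+1}=1$. So $u_1$ has a pole. By nilpotence $u_i=1$ for large $i$. Let $j\ge1$ be the last index for which $u_j$ has a pole.

The map $\overline N/Z\to\operatorname{End}(\mathfrak n)$ is a closed immersion, so $u_j$ has no pole modulo $Z$. Using a section of $\overline N\to\overline N/Z$, write $u_j=zu'$, where $u'$ is a morphism without a pole and $z$ takes values in $Z$. Then $V(z)\ne0$. Simultaneous conjugation of $g,k_1,\dots,k_j$ by $h\in\G(F)$ preserves $D_\tau\times\overline N^j$ and conjugates $u_j$. It therefore changes $z$ into $hzh^{-1}$, up to a map without a pole. As $\G(F)$ is Zariski dense, $V(z)$ is $\G$-stable.

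We claim that $\Pi=P_{N'}-P_{N(z)}$ is negligible. Put $\phi'=\Pi\phi$ and $c(h)=\langle\pi(h)\phi',\phi'\rangle$. Let $k$ and the $k_i$ range over $\prod_{\fp\mid\fa}\overline N(\cO_v)$, let $P_0$ be the average of $\pi(k)$, and let $g$ range over $\prod_{\fp\mid\fa}\Omega_\fp$. Since $\phi'$ is $\K$-invariant,
\begin{equation}\label{eq:vdc}
\|P_0\pi(h)\phi'\|^2=\E_k\,c(k^{-1}h^{-1}kh),\qquad|c(h)|\le\|P_0\pi(h)\phi'\|\,\|\phi'\| .
\end{equation}
We have $T_\fa=P_0T_\fa$. So the Cauchy--Schwarz inequality gives
\[
\|T_\fa\phi'\|^2\le\E\,c(u_1),\qquad0\le\E\,c(u_i)\le\|\phi'\|\,(\E\,c(u_{i+1}))^{1/2}.
\]
By (P2) the values of $u'$ are integral, so $\E\,c(u_j)=\langle A_\fa\phi',\phi'\rangle$. Lemma~\ref{lem:fourier} now gives $\|T_\fa\phi'\|^{2^j}\ll|\fa|^{-1/3}$, as claimed.

If instead $\Ad(g)|_{\mathfrak n}$ has a pole, we argue in the same way with $u_0=g^{-1}$ and $T_\fa^*$. In both cases we replace $N'$ by the larger group $N(z)$ and repeat. After finitely many steps $1-P_{N'}$ is a sum of negligible projections, and $\Ad:\G\to\GL(\mathfrak n)$ has no pole.

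\medskip\noindent\emph{Step 2: poles in the semi-simple part.}
Call an $F$-simple factor $H_i$ of $\G^{\rm sc}$ \emph{polar} if the projection $\G\to H_i^{\rm ad}$ has a pole. Such a factor centralizes $\overline N$. Indeed, the map from $\G$ onto its closed image in $\GL(\mathfrak n)$ has no pole, so the projection cannot factor through this image. The kernel of the action on $\mathfrak n$ therefore has non-trivial image in $H_i^{\rm ad}$, and so surjects onto it. Then $H_i$ maps into the unipotent radical of the image of $\G$ in $\GL(\mathfrak n)$, and so acts trivially. In particular $N'H_i$ is normal in $\tG$.

For polar $H_i$, the morphism $\G\times H_i\to H_i$, $(g,k)\mapsto g^{-1}kg$, has a pole. Otherwise its derivative at $k=1$ would have none, and $H_i^{\rm ad}$ is closed in $\operatorname{End}(\operatorname{Lie}H_i)$. Let $\phi\in(P_{N'}-P_{N'H_i})\cH^\K$. As in \eqref{eq:vdc}, and by (P1) and Corollary~\ref{cor:tau},
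\[
\|T_\fp\phi\|^2\le\E_{g\in\Omega_\fp}\E_{k\in H_i(\cO_v)}\langle\pi(g^{-1}kg)\phi,\phi\rangle\ll(q_v^{-\theta}+q_v^{-1})\|\phi\|^2 .
\]
So $T_\fp$ has norm at most a fixed negative power of $q_v$ on this subspace. Let $H$ be the product of the polar factors. Adding them one at a time, we see that $P_{N'}-P_{N'H}$ is a sum of negligible projections.

\medskip\noindent\emph{Step 3: the remaining poles.}
Put $Q=\tG/N'H$, whose unipotent radical is $\overline N$. A rational section of $\tG\to\G$ gives a rational map $\tilde g:X_\tau\dashrightarrow Q$. Let $C$ be the kernel of $Q\to\GL(\mathfrak n)\times(Q/\overline N)^{\rm ad}$. By Steps 1 and 2, $\tilde g$ has no pole modulo $C$. The group $C^\circ$ is a central extension of a torus by $Z$. So $C^\circ=T_0\times Z$, where the torus $T_0$ is normal in $Q$, hence central. It is the maximal central torus of $Q$.

Work over the strict henselization of the local ring of $X_\tau$ at $D_\tau$. Integral points of $Q/C$ lift to $Q$, and each component of $C$ has an integral point. So
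\begin{equation}\label{eq:factor}
\tilde g=\mu(\mathsf t)\,z\,g_0 ,
\end{equation}
where $\mu$ is a cocharacter of $T_0$, $z$ takes values in $Z$, and $g_0$ is integral. The relations $\langle\chi,\mu\rangle=\ord_{D_\tau}\chi(\tilde g)$, for the geometric characters $\chi$ of $Q$, determine $\mu$. As $D_\tau$ is geometrically irreducible, $\mu$ is defined over $F_\tau$. Thus $\mu(\mathsf t)^{-1}\tilde g$ is a rational map over $F_\tau$ with no pole modulo $Z$. The map $Q\to Q/Z$ has a section as a morphism of varieties. So \eqref{eq:factor} holds with rational maps $z,g_0$ over $F_\tau$, where $g_0$ has no pole.

Modulo $T_0$ the map $\tilde g$ is a homomorphism on $\G$. Conjugating as in Step 1 then shows that $V(z)$ is $\G$-stable. Put $\bN_\tau=N(z)H$. By (L), the group $Q(F_v)$ acts on $P_{N'H}\cH$. On the $\K_v$-invariant vectors of this space, \eqref{eq:factor} and (P1) give
\[
T_\fp=\pi(\mu(\varpi_v)^m)A_\fp+O(q_v^{-1}).
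\]
Operators at distinct places commute. Expanding the product over $\fp\mid\fa$ and applying Lemma~\ref{lem:fourier} to each divisor of $\fa$, we get
\[
\|T_\fa(P_{N'H}-P_\tau)\phi\|\ll\prod_{\fp\mid\fa}\bigl(q_v^{-1/3}+O(q_v^{-1})\bigr)\ll|\fa|^{-1/4}.
\]
This completes the proof of (3).

\medskip\noindent\emph{Step 4: the invariant vectors.}
Let $\nu_\tau$ be the norm from $F_\tau$ to $F$ of the central cocharacter $\mu^m$ of $\tG/\bN_\tau$. In this quotient $\mu(\mathsf t)^{-1}\tilde g$ has no pole, so (P1) gives (2).

The lifts $g$ in (1) exist by (L), and they commute with $\tG(\A)$ modulo $\bN_\tau(\A)$. So $U_\tau(x)$ is well defined and central. If $x\in F_\tau^\times$ is totally positive, (L) gives a lift $\gamma\in\tG(F)$, and then $\phi(x'\gamma)=\phi(\gamma x')=\phi(x')$ for $\phi\in P_\tau\cH$. Every idele class has a representative which is positive at the real places, so we obtain a representation of the idele class group. The formula for $|g|^y$ follows from $m\langle\chi,\mu\rangle=p_\tau(\chi)$ for $\chi\in M$.
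\end{proof}

For $t\in\R$, let $U_\tau^t$ be the value of $U_\tau$ at the idele with archimedean components $e^{-t/[F_\tau:\Q]}$ and finite components $1$. This idele has norm $e^{-t}$. For $I\subset\cT$ and $t\in\R^I$ put $U^t=\prod_{\tau\in I}U_\tau^{t_\tau}$.

\begin{lem}\label{lem:flow}
For fixed $I$, the operator $U^t$ depends only on $p(t)$.
\end{lem}

\begin{proof}
Let $Q_I$ be the quotient of $\G$ by the images of the $\bN_\tau$, $\tau\in I$. Its lattice of $F$-characters is $M$. The restriction of $\nu_\tau$ to $\Gm$ gives a central $F$-cocharacter $\mu_\tau$ of $Q_I$, which pairs with $M$ as $[F_\tau:F]p_\tau$. On the common range of the $P_\tau$, the operator $U^t$ is the exponential of the action of $-\sum t_\tau\mu_\tau/[F_\tau:\Q]$. If $p(t)=0$, this real cocharacter of the split centre of $Q_I$ is annihilated by $M$, and so it vanishes.
\end{proof}

\section{The leading pole}\label{sec:pole}

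\begin{thm}\label{thm:pole}
For some $\eta>0$, the function $(s-a)^b\sZ(s)$ extends holomorphically to $\Re s>a-\eta$, with polynomial growth in vertical strips. Its value at $s=a$ is positive.
\end{thm}

For a Dirichlet series with non-negative coefficients, these properties give an asymptotic formula of the shape \eqref{eq:main}, with a smaller $\eta$ and with leading coefficient
\begin{equation}\label{eq:tauber}
\frac1{a(b-1)!}\lim_{s\to a}(s-a)^b\sZ(s);
\end{equation}
see \cite[Appendix~A]{CT01}. So Theorem~\ref{thm:pole} implies Theorem~\ref{theo:M} and the first assertion of Theorem~\ref{theo:main}. Its proof occupies this section.

\subsection{Hecke $L$-functions}

Let $P^1_\tau$ be the average of $U_\tau$ over the compact group of idele classes of norm one. Let $r_\tau$ be the residue at $1$ of the partial zeta function $\zeta^S_{F_\tau}$. On $P_\tau\cH^\K$, for $\Re\zeta>1$, define $L_\tau^\flat(\zeta)$ by
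\begin{equation}\label{eq:L}
\prod_{\fp\nmid S}\bigl(1-|\fp|^{-\zeta}U_\tau(\varpi_\fp)\bigr)^{-1}=r_\tau P_\tau^1\int_0^\infty e^{-(\zeta-1)t}U_\tau^t\,\mathrm dt+L_\tau^\flat(\zeta).
\end{equation}
The spectrum of $U_\tau$ on this space consists of unitary Hecke characters $\chi$ of bounded finite conductor, unramified outside $S$. Under the spectral theorem, the left side of \eqref{eq:L} becomes $L^S(\zeta,\chi)$. The first term on the right becomes $r_\tau/(\zeta+i\vartheta-1)$ if $\chi=|\cdot|^{i\vartheta}$, and $0$ otherwise. This is exactly the polar part. By the convexity bound, the difference grows at most polynomially in $\zeta$ and in the archimedean parameters of $\chi$, for $\Re\zeta>1/2$.

Let $\Delta_\tau\ge1$ be one plus the Laplacian of $(F_\tau\otimes\R)^\times$, acting through $U_\tau$. For large $k$, it follows that $L_\tau^\flat(\zeta)\Delta_\tau^{-k}$ extends to $\Re\zeta>1/2$ as a holomorphic family of bounded operators, of polynomial growth. They are restrictions of central operators. Lifting vector fields to $\G(F_\infty)$, we find an invariant differential operator $\partial_\tau$ such that
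\begin{equation}\label{eq:partial}
P_\tau\phi=\Delta_\tau^{-k}P_\tau\partial_\tau\phi,\qquad\phi\in C_c^{2k}(Y)^\K .
\end{equation}

\subsection{Integrals over cones}

Let $I\subset\cT$ and let $d$ be the dimension of $\R^I\cap\ker p$. Choose Haar measures on this kernel and on $p(\R^I)$ whose product is the Lebesgue measure $\mathrm dt$.

\begin{lem}\label{lem:cone}
Let $\Psi(\zeta,u)$ be holomorphic for $\Re\zeta>-\eta$ and continuous in $u\in p(\R^I)$. Suppose that $\Psi(\zeta,u)\ll(1+|\zeta|)^ke^{-\eta|u|}$ in vertical strips. Then
\[
\zeta^d\int_{\R_{\ge0}^I}e^{-\zeta\ell(t)}\Psi(\zeta,p(t))\,\mathrm dt
\]
extends holomorphically to $\Re\zeta>-\eta'$ for some $\eta'>0$, with polynomial growth. If $I=\cT$, its value at $0$ is
\[
\alpha_0\int_{\im p}\Psi(0,u)\,\mathrm du,\qquad\text{where}\quad\alpha_0=\int_{\R_{\ge0}^\cT\cap\ker p}e^{-\ell(t)}\,\mathrm dt>0 .
\]
\end{lem}

\begin{proof}
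Let $V_u(x)$ be the volume of the part of the polyhedron $\{t\in\R^I_{\ge0}:p(t)=u\}$ on which $\ell(t)\le x$. Since all $\ell_\tau>0$, we have $V_u(x)\ll x^d$. At the vertices of this polyhedron $\ell\le C|u|$, for a constant $C$. For $x>C|u|$ the truncated polyhedron has constant combinatorial type, and its vertices are affine functions of $x$. So $V_u$ agrees there with a polynomial $R_u$ of degree at most $d$. By interpolation the coefficients of $R_u$ grow at most polynomially in $|u|$.

The integral of $e^{-\zeta\ell}$ over the polyhedron equals
\[
\zeta\int_0^\infty R_u(x)e^{-\zeta x}\,\mathrm dx+\zeta\int_0^{C|u|}(V_u(x)-R_u(x))e^{-\zeta x}\,\mathrm dx .
\]
The first term is a polynomial of degree at most $d$ in $1/\zeta$. The second is entire, and is $\ll|\zeta|(1+|u|)^{O(1)}e^{\eta|u|/2}$ for $\Re\zeta>-\eta/2C$. Integrating against $\Psi$ gives the continuation.

Let $I=\cT$ and $\zeta>0$. By scaling, $\zeta^d$ times the integral over the polyhedron is the integral of $e^{-\ell}$ over $\{t\ge0:p(t)=\zeta u\}$. This is uniformly bounded. By Lemma~\ref{lem:positive} it tends to $\alpha_0>0$ as $\zeta\to0$, for every $u\in\im p$.
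\end{proof}

\subsection{Meromorphic continuation}\label{sec:cont}

By Proposition~\ref{prop:param}, it suffices to continue $\langle\pi(f_{s,0})\phi_1,\phi_2\rangle$ for $\phi_i\in C_c^l(Y)^\K$ with $l$ large. For $J\subset\cT$ put
\[
\Pi_J=\prod_{\tau\in J}P_\tau\prod_{\tau\notin J}(1-P_\tau).
\]
These projections sum to $1$. For $v\notin S$, define an operator on $\Pi_J\cH^\K$ by
\[
B_v=\pi(f_v)\prod_{\tau\in J}\prod_{\fp\mid v}\bigl(1-|\fp|^{-s_\tau}U_\tau(\varpi_\fp)\bigr),
\]
where $\fp$ runs over all primes of $F_\tau$ above $v$. Those which are not good have $|\fp|\ge q_v^2$. After decreasing $\eta$ and $\eta_0$, Lemma~\ref{lem:local} and Theorem~\ref{thm:key}(2) give
\[
B_v=1+\sum_{\tau\notin J}\ \sum_{\fp\mid v\text{ good}}q_v^{-s_\tau}T_\fp+E_v,\qquad\|E_v\|\ll q_v^{-1-\eta_0}.
\]
The operator $E_v$ is built from $\pi(\G(F_v))$ and central operators, so it commutes with the operators at all other places. For large $\Re s$ we therefore have
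\begin{equation}\label{eq:expand}
\prod_{v\notin S}B_v=\sum_{(\fa_\tau)_{\tau\notin J}}\ \prod_{\tau\notin J}|\fa_\tau|^{-s_\tau}T_{\fa_\tau}\ {\prod_v}'(1+E_v).
\end{equation}
Here the $\fa_\tau$ are good ideals lying over disjoint sets of places, and $\prod'$ runs over the remaining $v\notin S$. The last product is holomorphic and uniformly bounded for $\Re s>a-\eta$ and $|y|<\eta$.

For $I\subset J$ put
\[
W_{I,J}(s,y)=\pi(f_S)\prod_{\tau\in I}r_\tau P^1_\tau\prod_{\tau\in J\setminus I}L_\tau^\flat(s_\tau)\prod_{v\notin S}B_v\ \Pi_J .
\]
By \eqref{eq:L}, for large $\Re s$,
\begin{equation}\label{eq:IJ}
\langle\pi(f_{s,0})\phi_1,\phi_2\rangle=\sum_{I\subset J\subset\cT}\int_{\R_{\ge0}^I}e^{-(s-a)\ell(t)}\langle U^tW_{I,J}(s,0)\phi_1,\phi_2\rangle\,\mathrm dt .
\end{equation}

\begin{lem}\label{lem:Psi}
For some $\eta>0$ and $k$, the function $\langle U^tW_{I,J}(s,0)\phi_1,\phi_2\rangle$ extends holomorphically to $\Re s>a-\eta$. In vertical strips it is $O((1+|s|)^ke^{-\eta|p(t)|})$ for $t\in\R^I$.
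\end{lem}

\begin{proof}
First consider $\langle U^tW_{I,J}(s,y)\phi_1,\phi_2\rangle$ for small $y$. By \eqref{eq:partial} we may replace each $L^\flat_\tau$ by $L^\flat_\tau\Delta_\tau^{-k}$, at the cost of differentiating $\phi_1$. Insert \eqref{eq:expand}. In each term apply Theorem~\ref{thm:key}(3) to the ideal $\fa_\tau$ of largest norm, taking for $A$ the product of all the other operators. The term is then
\[
\ll(1+|s|)^{O(1)}\prod_{\tau\notin J}|\fa_\tau|^{-\Re s_\tau-\theta/\#\cT}.
\]
If $J=\cT$ there is a single term, and the bound is immediate. So the series converges when $\Re s>a-\eta$ and $|y|<\eta$, for small $\eta$. Its sum is holomorphic and of polynomial growth, uniformly in $t$.

To get decay in $p(t)$, put $\phi^y(x)=|x|^y\phi(x)$. For any product $P'$ of the $P_\tau$, formula \eqref{eq:PN} gives
\[
\langle\pi(g)P'\phi_1,\phi_2\rangle=|g|^y\langle\pi(g)P'\phi_1^{-y},\phi_2^y\rangle .
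\]
For large $\Re s$, each factor of $W_{I,J}(s,0)$ is an absolutely convergent integral of operators $\pi(g)P'$. By Theorem~\ref{thm:key}(1), inserting the weight $|g|^y$ turns it into the corresponding factor of $W_{I,J}(s,y)$. Hence
\[
\langle U^tW_{I,J}(s,0)\phi_1,\phi_2\rangle=e^{-p(t)(y)}\langle U^tW_{I,J}(s,y)\phi_1^{-y},\phi_2^y\rangle .
\]
By analytic continuation this holds for $\Re s>a-\eta$. Now let $y$ run through the vertices of a small cube centred at $0$.
\end{proof}

By Lemmas~\ref{lem:flow} and~\ref{lem:Psi}, Lemma~\ref{lem:cone} applies to every term of \eqref{eq:IJ}. This proves the first assertion of Theorem~\ref{thm:pole}. If $I\ne\cT$, then $\R^I\cap\ker p$ is a proper subspace of $\ker p$, by Lemma~\ref{lem:positive}. So only $I=J=\cT$ can contribute a pole of order $b$.

\subsection{Positivity}

Take $\kappa=1$. In \eqref{eq:unfold}, choose smooth $\K$-invariant functions $h_i\ge0$ with $h_i(1)>0$ and $\int h_1\,\mathrm dg=\int h_2\,\mathrm dx=1$, supported in $\K$ times a small neighbourhood of $1$ in $\G(F_\infty)$. By (H3),
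\begin{equation}\label{eq:sandwich}
\langle\pi(f_{s,0})\phi_1,\phi_2\rangle/\sZ(s)\to1
\end{equation}
uniformly for $a<s<a+1$ as the neighbourhood shrinks.

Put $P^1=\prod_{\tau\in\cT}P^1_\tau$. For $u=p(t)$ with $t\in\R^\cT$, write $U(u)=U^t$. Define
\[
\Phi(g)=\int_{\im p}\langle\pi(g)U(u)P^1\phi_1,\phi_2\rangle\,\mathrm du .
\]
The function $P^1\phi_1$ is obtained from $\phi_1$ by repeated averaging. It is continuous, non-negative, positive at $1$ and supported in a slab. So the integrand is non-negative and is supported on a set of $u$ of bounded diameter. Hence $\Phi$ is bounded, continuous and non-negative.

On $P^1\cH^\K$ we have $U_\tau(\varpi_\fp)=U(p_\tau\log|\fp|)$, and this translation is absorbed by the integral over $u$. For $J=\cT$ the product $\prod B_v$ converges in norm, and the bound of Lemma~\ref{lem:Psi} holds uniformly for its partial products. Lemma~\ref{lem:cone} and dominated convergence therefore give
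\begin{equation}\label{eq:lead}
\lim_{s\to a}(s-a)^b\langle\pi(f_{s,0})\phi_1,\phi_2\rangle=\alpha_0\prod_{\tau\in\cT}r_\tau\cdot\lim_{S'}\prod_{v\in S'\setminus S}\zeta_v^{-1}\int_{\G(F_{S'})}\delta(g)\sH(g)^{-a}\Phi(g)\,\mathrm dg .
\end{equation}
Here $S'\supset S$ increases through finite sets of places, and $\zeta_v=\prod_{\tau\in\cT}\prod_{\fp\mid v}(1-|\fp|^{-1})^{-1}$.

As in \cite{Str22,CLTT}, we obtain a lower bound by shrinking the domain. For $v\notin S$, restrict $g_v$ to the union of $\K_v$ and the sets $\Omega'_\fp$ with $\fp\mid v$. By Theorem~\ref{thm:key}(2), $\Phi$ is then independent of $g_v$. The place $v$ contributes the positive factor
\[
\zeta_v^{-1}\Bigl(1+\sum_{\tau\in\cT}\ \sum_{\fp\mid v\text{ good}}q_v^{-1}\bigl(1+O(q_v^{-1/2})\bigr)\Bigr)=1+O(q_v^{-3/2}).
\]
So \eqref{eq:lead} is at least a positive multiple of $\int_{\G(F_S)}\delta\,\sH^{-a}\Phi$. We have $P^1\phi_1(\gamma_0)=P^1\phi_1(1)>0$, whence $\Phi(\gamma_0)>0$. As $\gamma_0$ is integral outside $S$, the integrand is positive near the image of $\gamma_0$ in $\G(F_S)$. Thus \eqref{eq:lead} is positive. With \eqref{eq:sandwich}, this completes the proof of Theorem~\ref{thm:pole}.\qed

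\section{The conjecture for the leading constant}\label{sec:constant}

\subsection{Set-up}

We are in the situation of Theorem~\ref{theo:main}, with $L$ adjoint rigid. Let $U$ be the complement in $X$ of the divisor $E$ of \eqref{eq:E}, so that $U\setminus\G$ has components indexed by $\cT\subset\cA$. By rigidity, $F[U]=F$.

Let $\Br_e\G\cong\Br_1\G/\Br F$ be the group of algebraic Brauer classes vanishing at $1$. The algebraic Campana Brauer group modulo constants is
\[
\mathscr B=\{\beta\in\Br_e\G:m_\alpha\partial_{D_\alpha}\beta=0\text{ for all }\alpha\in\cT\}.
\]
For $\beta\in\mathscr B$ put
\[
\widehat\tau(\beta)=\mathsf L^*(\Pic\overline U,1)\prod_v\mathsf L_v(\Pic\overline U,1)^{-1}\int_{\G(F_v)}\delta_v(g)\,e^{2\pi i\inv_v\beta(g)}\,\sH_v(g)^{-a}\,|\omega|_v .
\]
The measure $\sH_v^{-a}|\omega|_v$ is the one written as $\sH_v(D_\epsilon,\cdot)\tau_{U,v}/\sH_v(aL+K_X+D_\epsilon,\cdot)$ in \cite{CLTT}. Let $\Lambda^*\subset(\Pic U)_\R^\vee$ be the dual of the image of $\Eff^1(X)$, and put
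\[
\alpha((X,D_\epsilon),L)=\prod_{\alpha\in\cT}m_\alpha^{-1}\int_{\Lambda^*}e^{-\langle L,x\rangle}\,\mathrm dx .
\]
The constant of \cite[Conjecture~8.3]{CLTT} is
\begin{equation}\label{eq:conj}
\frac{\alpha((X,D_\epsilon),L)}{a(b-1)!}\sum_{\beta\in\mathscr B}\widehat\tau(\beta).
\end{equation}
We use two conventions which are implicit in \cite[Lemma~8.5 and Theorem~8.6]{CLTT}. Boundary components of weight $0$ count as part of the orbifold divisor. The measure $\mathrm dx$ gives $\Hom(\Pic U,\Z)$ covolume $1/\#(\Pic U)_{\rm tors}$.

We need two known facts about connected linear groups.
\begin{enumerate}
\item[(B1)] For $\beta\in\Br_e\G$, the function $\chi_\beta(g)=\exp(2\pi i\sum_v\inv_v\beta(g_v))$ is a character of $\G(\A)$. The map $\beta\mapsto\chi_\beta$ has kernel of order $\#\Sha(\G)$. Its image consists of the characters trivial on $\G(F)$, on $\G(F_\infty)^\circ$ and on the image of $(N\G^{\rm sc})(\A)$. See \cite[Section~8]{Sansuc} and \cite[Section~3]{Dem}.
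\item[(B2)] Give $M_\R^\vee$ the measure for which $\Hom(M,\Z)$ has covolume $1$. Then the fibre $Y^1$ of $Y\to M_\R^\vee$ over $0$ has volume $\#\Pic\G/\#\Sha(\G)$. This is \cite[Th\'eor\`eme~10.1]{Sansuc}, combined with Weil's conjecture on Tamagawa numbers, proved by Langlands, Lai, Kottwitz and Chernousov.
\end{enumerate}

\subsection{Verification}

\begin{thm}
The sum in \eqref{eq:conj} has finitely many non-zero terms, and \eqref{eq:conj} equals the leading coefficient \eqref{eq:tauber}.
\end{thm}

\begin{proof}
We first compute $\Phi$. Divide $\G$ by the images of all the $\bN_\alpha$, $\alpha\in\cT$, and then by the images of all the $\nu_\alpha$. By \eqref{eq:factor}, the map from $\G$ to this affine quotient has no pole along any $D_\alpha$ with $\alpha\in\cT$. It extends to $U$, so it is constant and the quotient is trivial. Hence the $\bN_\alpha$ generate $N\G^{\rm sc}$, and the $\nu_\alpha$ generate the maximal torus quotient of $\G$. In particular $p$ is surjective. We give $\im p$ the measure of (B2).

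Let $\mathcal N\subset\G(\A)$ be generated by the images of the $\bN_\alpha(\A)$ and of the lifts in Theorem~\ref{thm:key}(1). It contains the image of $(N\G^{\rm sc})(\A)$, hence all commutators, and it contains $\G(F_\infty)^\circ$. By the finiteness of class numbers \cite{Borel}, $\G(\A)/\G(F)\mathcal N\K$ is a finite abelian group. Let $\mathscr X$ be its character group. The elements of $\mathscr X$ are orthogonal on $Y^1$, since $\mathcal N$ surjects onto $M_\R^\vee$.

The function $\int U(u)P^1\phi_1\,\mathrm du$ is invariant under $\mathcal N\K$, so it equals $\sum_{\chi\in\mathscr X}c_\chi\chi$. Integration over $Y^1$ gives $c_\chi\vol(Y^1)=\int_Y\phi_1\overline\chi$. Each $\chi$ is $1$ on the supports of $h_1$ and $h_2$. Therefore
\[
\Phi=\frac{\int h_1\,\mathrm dx}{\vol(Y^1)}\sum_{\chi\in\mathscr X}\chi ,
\]
and $\int h_1\,\mathrm dx\to1$ as the support shrinks.

Next we compare $\mathscr X$ with $\mathscr B$. Let $\beta\in\Br_e\G$ and $\alpha\in\cT$. Since $\beta$ is algebraic, $\partial_{D_\alpha}\beta$ comes from $\mathrm H^1(F_\alpha,\Q/\Z)$. For almost all good $\fp$ and all $g\in\Omega_\fp$, the functoriality of residues \cite[Section~3.7]{CS} gives
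\[
\inv_v\beta(g)=\pm m_\alpha(\partial_{D_\alpha}\beta)(\mathrm{Frob}_\fp).
\]
For almost all good $\fp$ and $g\in\Omega'_\fp$ we also have $\chi_\beta(g)=\chi_\beta(\nu_\alpha(\varpi_\fp))$, by \eqref{eq:factor}. The good primes have density one. So $m_\alpha\partial_{D_\alpha}\beta=0$ if and only if the Hecke character $\chi_\beta\circ\nu_\alpha$ is trivial. If $\chi_\beta$ is non-trivial on $\K$, then one local factor of $\widehat\tau(\beta)$ vanishes. By (B1), the other $\beta\in\mathscr B$ map onto $\mathscr X$ with fibres of size $\#\Sha(\G)$. This proves the finiteness.

We have the exact sequence
\begin{equation}\label{eq:picU}
0\to M\to\Z^\cT\to\Pic U\to\Pic\G\to0 .
\end{equation}
Its analogue over $\overline F$ gives $\prod_{\alpha\in\cT}\zeta_{F_\alpha}(s)=\mathsf L(\overline M,s)\,\mathsf L(\Pic\overline U,s)$. So the factors $r_\alpha$ and $\zeta_v^{-1}$ in \eqref{eq:lead} combine with those in \eqref{eq:tam} to give the convergence factors of $\widehat\tau$. By \eqref{eq:sandwich}, \eqref{eq:lead} and (B2),
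\[
\lim_{s\to a}(s-a)^b\sZ(s)=\frac{\alpha_0}{\vol(Y^1)\,\#\Sha(\G)}\sum_{\beta\in\mathscr B}\widehat\tau(\beta)=\frac{\alpha_0}{\#\Pic\G}\sum_{\beta\in\mathscr B}\widehat\tau(\beta).
\]

It remains to compute $\alpha_0$. The substitution $x_\alpha=m_\alpha t_\alpha$ identifies $\R_{\ge0}^\cT\cap\ker p$ with $\Lambda^*$ and $\ell(t)$ with $\langle L,x\rangle$. It contributes the factor $\prod m_\alpha^{-1}$. Put $R=\Z^\cT/M$. The image of $\Hom(\Z^\cT,\Z)$ in $\Hom(M,\Z)$ has index $\#R_{\rm tors}$. So the measure induced on $R_\R^\vee$ by the Lebesgue measure in the $x_\alpha$ gives $\Hom(R,\Z)$ covolume $1/\#R_{\rm tors}$. By \eqref{eq:picU}, the sublattice $\Hom(\Pic U,\Z)$ has index $\#\Pic\G\cdot\#R_{\rm tors}/\#(\Pic U)_{\rm tors}$. Hence $\alpha_0=\#\Pic\G\cdot\alpha((X,D_\epsilon),L)$.
\end{proof}

This completes the proof of Theorem~\ref{theo:main}.

\section{Wonderful compactifications with arbitrary weights}\label{sec:dlt}

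We now prove Theorem~\ref{theo:dlt}. Write $\G=\prod\G_i$ with $\G_i$ adjoint and $F$-simple, so that $X=\prod X_i$. We take $\K$ and $\tG$ to be products, and $S\supset S_0$. Here $M=0$, and $a>0$ because $\rho_\alpha\ge2$.

Let $\delta$ be the indicator function of the Campana condition. Put $\sigma_\alpha=a\lambda_\alpha-\rho_\alpha+1$, so that $\sigma_\alpha\ge1/m_\alpha$ for $\alpha\in\cA'$. The allowed types involve only components with $m_\alpha<\infty$, and the critical ones form $b_0$ orbits, with representatives $\cT$. Lemma~\ref{lem:local}(2), Proposition~\ref{prop:param} and Theorem~\ref{thm:key} hold with the same proofs. The new point is that $\pi(f_S)$ may have poles on $\Re s=a$.

\begin{prop}\label{prop:dlt}
The series $\sZ(s)$ converges for $\Re s>a$ and extends meromorphically to $\Re s>a-\eta$ for some $\eta>0$. It has a pole of order $b$ at $a$. Outside the exceptional case of Theorem~\ref{theo:dlt}, all its other poles on $\Re s=a$ have smaller order.
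\end{prop}

\begin{proof}
Decompose the $\mathsf L^2$-space of each $\G_i$ into automorphic characters and their orthogonal complement. This splits $\cH^\K$ into finitely many pieces. On each piece we have $\G=\G'\times\G''$, where $\G'(\A)$ acts by a character $\chi$ of finite order, and each factor of $\G''$ acts through the complement of its characters. Let $\Pi$ be the projection onto the piece.

The only polar factor of a type coming from $X_i$ is $\G_i^{\rm sc}$. So $P_\tau$ is $1$ on the piece if $\tau$ comes from $\G'$, and $0$ otherwise. Let $J\subset\cT$ be the set of $\tau$ of the first kind. In the notation of Section~\ref{sec:cont}, the piece contributes
\begin{equation}\label{eq:piece}
\prod_{\tau\in J}L^S(s_\tau,\chi\circ\nu_\tau)\int_{\G''(F_S)}\Psi(s,g'')\int_{\G'(F_S)}f_S(g',g'')\chi(g')\,\mathrm dg'\,\mathrm dg''
\end{equation}
to $\langle\pi(f)\phi_1,\phi_2\rangle$, where $\Psi(s,g'')=\langle\pi(g'')\prod_vB_v\,\Pi\phi_1,\phi_2\rangle$.

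By \cite[Section~3]{GMO}, the matrix coefficients of $\G_i(\A)$ at $\K$-invariant vectors orthogonal to the characters are bounded by a fixed negative power of the height, times $\mathsf L^2$-Sobolev norms of the two vectors. Operators at finite places and elements of the other factors commute with the derivatives in these norms. Let $\sH''$ be a height on $\G''$ with exponents $\lambda_\alpha$. Taking a geometric mean over the factors of $\G''$, we see that the matrix coefficient in each term of \eqref{eq:expand} is $O(\sH''(g'')^{-\theta})$ for some $\theta>0$. Take the geometric mean of this and the bound of Theorem~\ref{thm:key}(3). It follows that $\Psi$ is holomorphic for $\Re s>a-\eta$ and is $O(\sH''(g'')^{-\theta/2})$.

We turn to the inner integral in \eqref{eq:piece}. Near an $F_v$-point of the compactification of $\G'$, the boundary components through the point are cut out by coordinates $x_j\in F_v$, since each $D_\alpha$ is smooth. By (B1) we have $\chi=\chi_\beta$ for some $\beta$. Its residue along $x_j=0$ is a constant class $\chi_j\in\mathrm H^1(F_v,\Q/\Z)$. By purity, $\beta$ differs from the sum of the cyclic algebras $(\chi_j,x_j)$ by a class unramified at the point. So near the point $\chi_v$ is a constant times a product of finite order characters of the $x_j$, which we again call $\chi_j$.

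For $v\in S_0$ the inner integrand is thus locally $\sH''(g'')^{-s}\prod_j\chi_j(x_j)|x_j|_v^{s\lambda_j-\rho_j}$ times a function which is smooth on $X$. These are local Tate integrals. Only components in $\cA'$ occur, and those with $\sigma_j>0$ give no pole near $\Re s=a$. At most $d_v$ coordinates have $\sigma_j=0$, and each gives at most simple poles. On $\Re s=a$ these lie at $s=a$ if $v$ is archimedean, and in $a+(2\pi i/\log q_v)\Q$ if $v$ is finite. For $v\in S\setminus S_0$, the support of $\delta_v$ stays away from the components of weight $1$, so there is no pole.

After clearing the poles, the inner integral is $O(\sH''(g'')^{-\Re s})$, locally uniformly in $s$. The decay of $\Psi$ then makes the outer integral converge for $\Re s>a-\eta$, if $\eta$ is small. So all poles on $\Re s=a$ have order at most $b$. A pole of order $b$ at $s\ne a$ requires $b_0=0$ and a contribution from every $v$ with $d_v>0$. These $v$ must then be finite, with commensurable $\log q_v$, which is the exceptional case.

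It remains to show that $\sZ(s)\gg(s-a)^{-b}$ as $s\to a^+$. We may change the height by a bounded factor, and shrink the support of $\delta_v$ to $\K_v\gamma_0\K_v$ for $v\in S\setminus S_0$. In this way $\sZ$ becomes a product over the $\G_i$. The number $b$ is the sum of the contributions of the factors, and a factor contributing $0$ needs no argument. So assume that $\G$ is $F$-simple and $b\ge1$.

The piece with $\G''=\G$ is holomorphic at $a$. Let $\mathscr X$ be the group of $\K$-invariant automorphic characters with $\chi\circ\nu_\tau=1$ for all $\tau\in\cT$. The other characters give poles of order less than $b$. By \eqref{eq:sandwich},
\[
\sZ(s)\gg\int_{\G(\A)}\delta(g)\sH(g)^{-s}\sum_{\chi\in\mathscr X}\chi(g)\,\mathrm dg+O((s-a)^{1-b}).
\]
The integrand is non-negative. For $v\in S$, restrict $g_v$ to $\gamma_0\G(F_v)^+$, where $\G(F_v)^+$ is the image of $\G^{\rm sc}(F_v)$. For $v\notin S$, restrict $g_v$ to the union of $\K_v$ and the $\Omega'_\fp$. Every $\chi\in\mathscr X$ equals $1$ on this set.

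The places outside $S$ contribute $\gg(s-a)^{-b_0}$, and those in $S\setminus S_0$ contribute $\gg1$. The subgroup $\G(F_v)^+$ is open of finite index, and a fixed translation changes $\sH_v$ by a bounded factor. So each $v\in S_0$ contributes $\gg\int_{\G(F_v)}\sH_v^{-s}\gg(s-a)^{-d_v}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:dlt}]
We follow the proof of the Wiener--Ikehara theorem. Let $\mathsf m$ be the measure on $\R$ with mass $\sH(\gamma)^{-a}$ at $\log\sH(\gamma)$ for each $\gamma\in\G(F)_\epsilon$. Its Laplace transform is $\sZ(a+s)$. Let $h$ be a Schwartz function with $\widehat h$ supported in an interval $[-R,R]$ such that $a$ is the only pole of order $b$ in $a+i[-R,R]$. Subtracting the finitely many principal parts on this segment and applying Fourier inversion, we get
\begin{equation}\label{eq:WI}
\int h(x-T)\,\mathrm d\mathsf m(x)=T^{b-1}\Bigl(c'\int h+o(1)\Bigr),\qquad T\to\infty,
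\end{equation}
where $c'=\lim_{s\to a}(s-a)^b\sZ(s)/(b-1)!>0$.

Take $R$ small and $h\ge0$ positive on $[0,1]$. This gives $\mathsf m([T,T+1])\ll(1+|T|)^{b-1}$. Using this to bound the tails in \eqref{eq:WI}, we get $\mathsf m([T-C,T+C])\gg T^{b-1}$ for a large constant $C$. Since
\[
\sN(\G(F)_\epsilon,\cL,e^T)=e^{aT}\int_{x\le T}e^{a(x-T)}\,\mathrm d\mathsf m(x),
\]
the order of magnitude follows.

Outside the exceptional case every $R$ is allowed. The measures $T^{1-b}\mathsf m(\,\cdot+T)$ are uniformly tempered, and the functions $h$ are dense in the Schwartz space. So these positive measures converge vaguely to $c'\,\mathrm dx$. The asymptotic formula follows, with $c=c'/a$.
\end{proof}

\end{document}
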